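\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\psum}{\sideset{}{^*}\sum}
\newcommand{\fsum}{\sideset{}{^\flat}\sum}
\newcommand{\lle}{\preccurlyeq}

\title[The first moment of cubic Hecke $L$-functions]{Square-Root Cancellation in the First Moment of Cubic Hecke $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

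\begin{document}

\begin{abstract}
We evaluate the smoothed first moment of cubic Hecke $L$-functions over $\mathbb{Q}(\sqrt{-3})$, with squarefree conductors of norm about $Q$, at every point $s=\sigma+it$ of the critical strip. The error term is $O(Q^{1/2+\epsilon}+Q^{1-\sigma+\epsilon})$, unconditionally. At $s=\frac12$ the exponent $\frac12$ replaces the exponents $\frac45$ of Hamdar and $\frac{13}{18}$ of Diaconu, Ion, Pa\c{s}ol and Popa. At the transition point $s=\frac13$ the exponent $\frac23$ replaces $\frac9{10}$. A zero-free half-plane gives a further power saving off the central line.

The main step is a Lindel\"of bound in mean square for a double Dirichlet series twisted by cubic characters. We prove it by comparing the mean square at two scales, which cancels the Gauss sum bias in the cubic large sieve.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

The error term in a moment of $L$-functions records how much cancellation takes place across the family, and it decides which lower order terms can be seen. For a smoothed first moment at the central point, over a family of size $Q$, the natural target is $Q^{1/2+\epsilon}$. For quadratic Dirichlet characters this bound is known from the work of Goldfeld and Hoffstein \cite{GH} and Young \cite{You}. We prove it for cubic characters, together with the corresponding bound in the whole critical strip.

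Let $K=\mathbb{Q}(\omega)$ with $\omega=e^{2\pi i/3}$, let $N$ be the norm, and put
\[
\cF_3=\Big\{\chi_q=\Big(\frac{\cdot}{q}\Big)_3:\ q\in\mathbb{Z}[\omega]\text{ squarefree},\ q\equiv1\ (\mathrm{mod}\ 9),\ q\ne1\Big\}.
\]
Fix a smooth function $\Phi$ with compact support in $(0,\infty)$ and Mellin transform $\widetilde\Phi$. We study
\[
\cM(s,Q)=\sum_{\chi_q\in\cF_3}L(s,\chi_q)\,\Phi\Big(\frac{Nq}{Q}\Big),\qquad \sigma=\Re s\in[0,1].
\]

Luo \cite{Luo} found the main term at $s=\frac12$, with error $O(Q^{21/22+\epsilon})$. Over function fields, David and Meisner \cite{DM} showed that the moment changes its behaviour at $s=\frac13$. Hamdar \cite{Ham} established this transition over $K$. He found two main terms, of sizes $Q$ and $Q^{4/3-s}$, with error $O(Q^{(11-6\sigma)/10+\epsilon})$. At the central point, Diaconu, Ion, Pa\c{s}ol and Popa \cite{DIPP} then lowered the exponent from $\frac45$ to $\frac{13}{18}$, for a family that differs from $\cF_3$ only at the prime above $3$ (see Remark \ref{rem:family}). Our main result is the following.

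\begin{theorem}\label{thm:main}
Let $\epsilon>0$ and $0\le\sigma\le1$. If $s\ne\frac13$, then
\[
\cM(s,Q)=C_s\widetilde\Phi(1)Q+E_s\widetilde\Phi(4/3-s)Q^{4/3-s}+O\big(Q^{1/2+\epsilon}+Q^{1-\sigma+\epsilon}\big),
\]
with $C_s$ and $E_s$ given in \eqref{eq:CE} and \eqref{eq:Cs}. A main term is to be omitted when the error term absorbs its power of $Q$. At $s=\frac13$ we have
\[
\cM(1/3,Q)=C_{1/3}\widetilde\Phi(1)Q\log Q+C_\Phi Q+O\big(Q^{2/3+\epsilon}\big),
\]
with $C_{1/3}>0$ and $C_\Phi$ given in \eqref{eq:C13}. The implied constants depend on $s$, $\Phi$ and $\epsilon$.
\end{theorem}

\begin{remark}
At the central point this reads
\[
\cM(1/2,Q)=C_{1/2}\widetilde\Phi(1)Q+E_{1/2}\widetilde\Phi(5/6)Q^{5/6}+O\big(Q^{1/2+\epsilon}\big).
\]
For $\sigma<\frac12$ the functional equation gives each summand a factor of size $Q^{1/2-\sigma}$, so the error term represents square-root cancellation there too. Both main terms are separated from the error for $0<\sigma<\frac56$. The corresponding range in \cite{Ham} is $\frac16<\sigma<\frac7{12}$.
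\end{remark}

Off the central line, information on zeros takes us past square-root cancellation.

\begin{theorem}\label{thm:zero}
Let $\frac12\le\theta<1$, and suppose that no finite order Hecke $L$-function over $K$ vanishes in $\Re s>\theta$. Then Theorem \ref{thm:main} holds with error term $O(Q^{b_\theta(\sigma)+\epsilon})$, where
\[
b_\theta(\sigma)=\begin{cases}
\frac12+\frac{3}{5-2\theta}\big(\frac12-\sigma\big)&\text{if }0\le\sigma\le\frac12,\\[2pt]
\frac12-\frac{1-\theta}{2-\theta}\big(\sigma-\frac12\big)&\text{if }\frac12\le\sigma\le1.
\end{cases}
\]
\end{theorem}

The main theorem of the preprint \cite{OAI} is that $\theta=\frac78$ is permissible. The two exponents then become $(25-24\sigma)/26$ and $(5-\sigma)/9$, and both main terms are separated for $0\le\sigma<\frac78$. Under GRH this range is $0\le\sigma<1$. Theorem \ref{thm:main} does not use \cite{OAI}.

We now describe the proof. As in \cite{DW,DIPP}, we sieve for squarefree $q$ inside a double Dirichlet series. This produces the series of Friedberg, Hoffstein and Lieman \cite{FHL}, twisted by a cubic character of conductor $d$. We need the Lindel\"of bound for these twists on average over $Nd\le D$. The functional equations give three expansions, and the product of their lengths is $(Nd)^2$. (For this use of functional equations in the quadratic case, see Blomer \cite{Blo} and Dahl \cite{Dah}.) So we must bound the mean square of sums $\sum_m a(m)\chi_m(d)$ of length up to $D^{2/3}$.

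Heath-Brown's cubic large sieve \cite{HB} does this without loss only up to length $D^{1/2}$. Dunn and Radziwi\l\l\ \cite{DR} showed under GRH that the loss is real, and their dispersion estimate traces it to the cubes among the Poisson frequencies. An unconditional lower bound is given in \cite{FDH}. Our starting point is that, for arbitrary coefficients, the excess is proportional to $D^{2/3}$. It therefore cancels when we compare two values of $D$ (Proposition \ref{prop:disp}). Since $\frac23<1$, a power loss at one scale would force a larger loss at a smaller scale, and iteration removes the loss. In the proof of Proposition \ref{prop:disp} we also merge a squared variable with a Poisson frequency, a device used by de Faveri \cite{dF}.

The argument uses $\chi_d^2=\overline{\chi}_d$ throughout, and we prove nothing about the conjectures of \cite{DM,Ham} for characters of order $\ell\ge4$. We also do not claim that our error terms have the true order of magnitude.

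\section{Background and Preliminaries}

The letter $\epsilon$ denotes an arbitrarily small positive number, and $A$ a large one which may depend on $\epsilon$. Both may change from line to line. Bounds for holomorphic functions are uniform when the real parts of the variables lie in a compact set.

\subsection{Residue Symbols and Gauss Sums}

Put $\lambda=\sqrt{-3}$, and call an element of $\mathbb{Z}[\omega]$ \emph{primary} if it is $\equiv1\pmod 3$. Each nonzero element is uniquely $\iota m$, where $m$ is primary and $\iota$ is a unit times a power of $\lambda$. Sums run over primary elements unless stated otherwise. A subscript such as $m\ne0$ indicates a sum over all nonzero elements, and a star restricts a sum to squarefree elements. The letter $p$ denotes a primary prime, and $P=Np$. We write
\[
\nu(m)=\prod_{p^j\|m,\ j\ge3}P^{j/3}.
\]

Cubic reciprocity states that $\chi_q(m)=\chi_m(q)$ for primary $m,q$. Let $\cE=\{\omega^i\lambda^j:0\le i,j\le2\}$. By the supplementary laws, the maps $q\mapsto\chi_q(\eta)$ with $\eta\in\cE$ are the nine characters of the group of primary classes modulo $9$. We call them the \emph{characters modulo $9$}. The cube of a primary element is $\equiv1\pmod9$.

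Let $e(x)=e^{2\pi i(x+\bar x)}$ and $g(k,q)=\sum_{x\bmod q}\chi_q(x)e(kx/q)$. Put $g(q)=g(1,q)$ and $\tilde g(k,q)=g(k,q)(Nq)^{-1/2}$. We use the following standard facts (see \cite{HBP} or \cite[\S2.2]{Ham}). First,
\begin{equation}\label{eq:g1}
g(mk,q)=\overline\chi_q(m)g(k,q),\qquad g(k,q_1q_2)=g(k,q_1)g(kq_1,q_2)
\end{equation}
when $(m,q)=(q_1,q_2)=1$. Next, $|g(p)|^2=P$, and for $b\ge1$,
\begin{equation}\label{eq:g2}
g(p^a,p^b)=\begin{cases}
P^b-P^{b-1}&\text{if }3\mid b\text{ and }b\le a,\\
-P^a,\ \ P^ag(p),\ \ P^a\overline{g(p)}&\text{if }b=a+1\equiv0,1,2\ (\mathrm{mod}\ 3)\text{ respectively},\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\subsection{Hecke $L$-functions and the Kubota Series}

For a function $\phi$ on $\mathbb{Z}[\omega]$ that is periodic modulo $c$, let
\[
\zeta(s,\phi)=\sum_{m\ne0}\frac{\phi(m)}{(Nm)^s},\qquad \widehat\phi(h)=\sum_{x\bmod c}\phi(x)e\Big(\frac{hx}{\lambda c}\Big).
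\]
By Poisson summation, $\zeta(s,\phi)$ is holomorphic except for a simple pole at $s=1$ with residue $2\pi\widehat\phi(0)/(\sqrt3Nc)$, and
\begin{equation}\label{eq:poisson}
\zeta(s,\phi)=\gamma(s)(Nc)^{-s}\zeta(1-s,\widehat\phi),\qquad \gamma(s)=3^{1/2-s}(2\pi)^{2s-1}\frac{\Gamma(1-s)}{\Gamma(s)}.
\end{equation}

For any $k\ne0$ define
\[
\cL(k,w)=\sum_q\frac{\chi_q(k)}{(Nq)^w},\qquad \psi(k,z)=\sum_q\frac{g(k,q)}{(Nq)^z}.
\]
The first is a Hecke $L$-function of modulus $9k$. The second is Kubota's series, which converges absolutely and is $O((Nk)^\epsilon)$ for $\Re z>\frac32$. With $\zeta_\lambda(s)=(1-3^{-s})\zeta_K(s)$, set
\[
\psi^*(k,z)=(z-\tfrac43)(z-\tfrac23)\zeta_\lambda(3z-2)\psi(k,z).
\]

\begin{lemma}[Kubota, Patterson]\label{lem:kubota}
The function $\psi^*(k,z)$ is entire and of finite order. For primary $k$ and $\eta\in\cE$,
\[
\psi^*(\eta k,z)=(Nk)^{1-z}\sum_{\eta'\in\cE}c_{\eta,\eta'}(k,z)\,\psi^*(\eta'k,2-z).
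\]
The coefficients depend on $k$ only modulo $9$. For $\Re z<\frac43$ they are holomorphic and $O((1+|z|)^A)$.
\end{lemma}

See \cite[Theorem 6.1]{Pat}. The form above is the main theorem of \cite{BB} with $n=3$ and $S=\{\infty,\lambda\}$. Apart from an exponential in $z$, each coefficient is a Laurent polynomial in $3^{-z}$ multiplied by
\[
\frac{\Gamma(\frac43-z)\Gamma(\frac53-z)}{\Gamma(z-\frac23)\Gamma(z-\frac13)(1-3^{3z-4})}.
\]
The functional equations and the Phragm\'en--Lindel\"of principle give the crude bounds
\begin{equation}\label{eq:crude}
\begin{aligned}
(w-1)\cL(k,w)&\ll (Nk)^{\max(0,\,1-\Re w)+\epsilon}(1+|w|)^A,\\
\psi^*(\eta k,z)&\ll (Nk)^{\max(0,\,3/2-\Re z)+\epsilon}(1+|z|)^A.
\end{aligned}
\end{equation}

\subsection{The Large Sieve}

The next lemma is a special case of \cite[Theorem 1.1]{dF}. We include a short deduction from earlier results.

\begin{lemma}\label{lem:ls}
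For $H,Y\ge1$ and any complex numbers $\alpha(n)$,
\[
\sum_{\substack{Nk\le H\\k\text{ cubefree}}}\Big|\psum_{Nn\le Y}\alpha(n)\chi_k(n)\Big|^2\ll(HY)^\epsilon\big(H+Y+(HY)^{2/3}\big)\sum_n|\alpha(n)|^2.
\]
\end{lemma}

\begin{proof}
For squarefree $k$ this is \cite[Theorem 2]{HB}. In general write $k=k_1k_2^2$ with $k_1k_2$ squarefree, and let $B=H^{2/3}Y^{-1/3}$. Applying the squarefree case for each $k_2$ with $Nk_2\le B$ gives the factor $(HY)^\epsilon(H+BY+(HY)^{2/3})$. The $\chi_k$ with $Nk_2>B$ are distinct primitive characters whose moduli $k_1k_2$ have norm at most $H/B$. For these the classical large sieve \cite{Hux} gives the factor $Y+(H/B)^2$.
\end{proof}

\subsection{The Generating Series}

From now on we write
\[
u=1-s,\qquad z=s+w.
\]
A \emph{tube} is a subset of $\mathbb{C}^2$ defined by requiring $(\Re s,\Re w)$ to lie in a connected open set, its base. A holomorphic function on a tube, possibly depending on a parameter $X\geq1$, has \emph{polynomial growth} if it is $O(X^A(1+|s|+|w|)^A)$ over each compact subset of the base.

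By Bochner's theorem \cite[Theorem 2.5.10]{Hor}, such a function extends to the convex hull of the tube. The extension again has polynomial growth. Indeed, over a relatively compact connected open part of the base, the function becomes bounded after division by $(X(s+c)(w+c))^A$ with $c$ large. The extension of a function $f$ takes no new value $a$, because $1/(f-a)$ extends as well.

For $\Re w$ large, define
\[
\cA(s,w)=\psum_{q\equiv1\ (\mathrm{mod}\ 9)}\frac{L(s,\chi_q)}{(Nq)^w},\qquad \cA^\circ(s,w)=(w-1)(z-\tfrac43)\big(\cA(s,w)-\zeta_K(s)\big).
\]
Subtracting $\zeta_K(s)$ removes the term $q=1$. The rest of the paper proves the following theorem.

\begin{theorem}\label{thm:cont}
The function $\cA^\circ$ extends holomorphically, with polynomial growth, to
\[
\cR=\{\Re w>\tfrac12,\ \Re z>1\}.
\]
Under the hypothesis of Theorem \ref{thm:zero}, the same holds on a convex tube that contains $\cR$ and all points with $0\le\sigma\le1$ and $\Re w>b_\theta(\sigma)$.
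\end{theorem}

\begin{proof}[Deduction of Theorems \ref{thm:main} and \ref{thm:zero}]
By Mellin inversion,
\[
\cM(s,Q)=\frac1{2\pi i}\int_{(3)}\frac{\cA^\circ(s,w)}{(w-1)(s+w-\frac43)}\widetilde\Phi(w)Q^w\,dw.
\]
Move the line to $\Re w=\max(\frac12,1-\sigma)+\epsilon$, or to $\Re w=b_\theta(\sigma)+\epsilon$. The new integral is the error term. For $s\ne\frac13$ the residues give the main terms, with
\begin{equation}\label{eq:CE}
C_s=\frac{\cA^\circ(s,1)}{s-\frac13},\qquad E_s=\frac{\cA^\circ(s,\frac43-s)}{\frac13-s}.
\end{equation}
For $s=\frac13$ there is a double pole at $w=1$, which gives
\begin{equation}\label{eq:C13}
C_{1/3}=\cA^\circ(\tfrac13,1)=\lim_{s\to1/3}(s-\tfrac13)C_s,\qquad C_\Phi=\frac{d}{dw}\Big(\cA^\circ(\tfrac13,w)\widetilde\Phi(w)\Big)\Big|_{w=1}.
\end{equation}

To evaluate $C_s$ we sum over $q$ first. For $\sigma>2$ and $\Re w>\frac12$,
\begin{equation}\label{eq:msum}
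\cA(s,w)=\frac{1}{9(1-3^{-s})}\sum_{\eta\in\cE}\sum_m\frac{1}{(Nm)^s}\,\frac{\cL(\eta m,w)}{\cL(\eta^2m^2,2w)}.
\end{equation}
The quotient has a pole at $w=1$ only if $\eta=1$ and $m$ is a cube. The residue is then $\frac{\pi}{4\sqrt3\,\zeta_K(2)}\prod_{p\mid m}(1+P^{-1})^{-1}$. Summing over $m$ and continuing analytically in $s$, we get
\begin{equation}\label{eq:Cs}
C_s=(1+3^{-s}+3^{-2s})\frac{\pi\,\zeta_K(3s)}{36\sqrt3\,\zeta_K(2)}\prod_p\Big(1-\frac1{P^{3s}(P+1)}\Big)\qquad(\sigma>0).
\end{equation}
In particular $C_{1/3}>0$.
\end{proof}

The function $E_s$ is meromorphic for $\sigma<\frac56$ and has a pole at $\frac13$, so its zeros are isolated. For $0\le s<\frac7{12}$, $s\neq\frac13$, it is necessarily the coefficient of the term of size $Q^{4/3-s}$ in \cite{Ham}, which is expressed there through Patterson's residue formula.

\section{The Dispersion Estimate}

In this section $r$ and $d_0$ are primary, and $\sum^\flat$ runs over squarefree $d\equiv d_0\pmod9$ with $(d,r)=1$. Let $D>0$, $M\ge1$ and $X=(2+D)M\,Nr$. Given arbitrary complex numbers $a(m)$, put
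\[
F(d)=\sum_{Nm\le M}a(m)\chi_m(d),\qquad \|a\|^2=\sum_{Nm\le M}\nu(m)|a(m)|^2.
\]

\begin{proposition}\label{prop:disp}
Let $\Psi$ be smooth with compact support in $(0,\infty)$, and suppose that $\widetilde\Psi(\frac23)=0$. Then
\[
\fsum_d\Psi\Big(\frac{Nd}{D}\Big)|F(d)|^2\ll_{\Psi,\epsilon}X^\epsilon(D+M^{3/2})\|a\|^2.
\]
\end{proposition}

The dual sums will be bounded with the following lemma.

\begin{lemma}\label{lem:gls}
Let $L,H,Y\ge1$. With $h$ and $n$ restricted to cubefree elements,
\[
\psum_{Nl\le L}\ \sum_{Nh\le H}\Big|\sum_{Nn\le Y}\alpha(n)\overline\chi_n(l)\tilde g(h,n)\Big|^2\ll(LHY)^\epsilon\big(LY+LH+(LHY)^{2/3}\big)\sum_n|\alpha(n)|^2.
\]
\end{lemma}

\begin{proof}
Write $n=n_1n_2^2$ with $n_1n_2$ squarefree. By \eqref{eq:g1} and \eqref{eq:g2}, $\tilde g(h,n)$ vanishes unless $h=n_2h'$. In that case it equals $\tilde g(n_2,n)\overline\chi_n(h')$, and $|\tilde g(n_2,n)|^2=Nn_2$. By Cauchy--Schwarz over the divisors $n_2$ of $h$, the left side is
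\[
\ll H^\epsilon\sum_{n_2}Nn_2\psum_{Nl\le L}\ \sum_{\substack{Nh'\le H/Nn_2\\h'\text{ cubefree}}}\Big|\psum_{Nn_1\le Y/(Nn_2)^2}\alpha_{n_2}(n_1)\overline\chi_{n_1}(lh')\Big|^2,
\]
where $|\alpha_{n_2}(n_1)|\le|\alpha(n_1n_2^2)|$. Write $lh'=kt^3$ with $k$ cubefree. Then $t\mid l$, so $Nt\le L$, and each pair $(k,t)$ occurs $O((LH)^\epsilon)$ times. For fixed $n_2$ and $t$, Lemma \ref{lem:ls} bounds the sum over $k$ by
\[
(LHY)^\epsilon\Big(\frac{LH}{N(n_2t^3)}+\frac{Y}{(Nn_2)^2}+\frac{(LHY)^{2/3}}{N(n_2t)^2}\Big)\sum_{n_1}|\alpha_{n_2}(n_1)|^2.
\]
Summing over $t$ and $n_2$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:disp}]
We may assume $D\gg1$, since otherwise the sum is empty.

\emph{Step 1: large square factors.} Insert $\mu^2(d)=\sum_{l^2\mid d}\mu(l)$, write $d=l^2d'$, and restrict to a dyadic range $L\le Nl<2L$. The sum of $1/\nu(v)$ over cubefull $v$ with $Nv\le M$ is $O(X^\epsilon)$. Separate the cubefull part of $m$ by Cauchy--Schwarz with the weight $\nu$. Then apply the dual form of Lemma \ref{lem:ls} to the sum over $l$, for each of the $O(D/L^2)$ values of $d'$. The contribution of our range is
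\[
\ll X^\epsilon DL^{-2}\big(L+M+(LM)^{2/3}\big)\|a\|^2,
\]
which is acceptable if $L>M^{1/2}$. From now on $L\le M^{1/2}$.

\emph{Step 2: common factors.} Expand $|F(d)|^2$ as a sum over $m,m'$. Write $m=vn$ and $m'=v'n'$, where $v$ and $v'$ collect the full powers of those primes that divide both $m$ and $m'$, or whose cube divides one of them. For a given pair $v,v'$, the variables $n,n'$ run over cubefree elements coprime to each other and to $vv'$. Let $a_v^2=\sum_n|a(vn)|^2$, summed over cubefree $n$ coprime to $v$.

Given $v$, the element $v'$ is a divisor of $v^2$ times a cubefull element. Hence $\sum_{v'}1/\nu(v')\ll X^\epsilon$. By the inequality of arithmetic and geometric means and by symmetry,
\[
\sum_{v,v'}a_va_{v'}\le\sum_{v,v'}\frac{\nu(v)}{\nu(v')}a_v^2\ll X^\epsilon\|a\|^2.
\]
It is thus enough to bound the contribution of one pair $v,v'$ by $X^\epsilon(D+M^{3/2})a_va_{v'}$.

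Let $\xi$ be the primitive character modulo $c$ that induces $\chi_v\overline\chi_{v'}$. Here $c$ is primary and squarefree, and $c^2\mid vv'$. Detect the condition $(d',rvv')=1$ by M\"obius inversion, writing $d'=fx$ with $f\mid rvv'$, and fix one of the $O(X^\epsilon)$ values of $f$. Also fix the classes of $n,n'$ modulo $9$, and dyadic ranges $Y\le Nn<2Y$ and $Y'\le Nn'<2Y'$. Thus $Y\le M/Nv$ and $Y'\le M/Nv'$.

\emph{Step 3: Poisson summation.} The innermost sum is now
\[
\sum_{x\ne0}\phi(x)\Psi\Big(\frac{Nx}{D'}\Big),\qquad D'=\frac{D}{N(l^2f)},\qquad \phi(x)=\mathbf 1_{l^2fx\equiv d_0\,(9)}\,\xi(x)\chi_n(x)\overline\chi_{n'}(x).
\]
The function $\phi$ is periodic modulo $c_1=9cnn'$. Let $x_0$ solve $x_0l^2fcnn'\equiv d_0\pmod9$. The Chinese remainder theorem gives
\[
\widehat\phi(h)=e\Big(\frac{hx_0}{9\lambda}\Big)\,\xi(9nn')\overline\xi(h)\widehat\xi(1)\,\chi_n\overline\chi_{n'}(9\lambda c)\,g(h,n)\overline{g(h,n')},
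\]
where $|\widehat\xi(1)|=(Nc)^{1/2}$. We have used $\chi_n(n')\overline\chi_{n'}(n)=1$. Since their classes are fixed, $x_0$ does not depend on $n$ or $n'$.

Apply Mellin inversion and \eqref{eq:poisson}. The pole of $\zeta(s,\phi)$ is present only when $c=n=n'=1$, and after summing over $l$ it contributes $O(Da_va_{v'})$. Write each nonzero frequency as $h=\iota h_0b^3$, with $h_0,b$ primary and $h_0$ cubefree. Since $n,n'$ are cubefree, \eqref{eq:g1} and \eqref{eq:g2} give
\[
\widehat\phi(\iota h_0b^3)=\widehat\phi(\iota h_0)\mathbf 1_{(b,cnn')=1}.
\]
Summing over $b$, we find that the nonzero frequencies contribute
\[
\frac{D'}{Nc_1}\sum_{\iota,h_0}\frac{\widehat\phi(\iota h_0)}{2\pi i}\int_{(2)}\widetilde\Psi(1-t)\gamma(1-t)\zeta_\lambda(3t)\prod_{p\mid cnn'}(1-P^{-3t})\Big(\frac{Nc_1}{D'N(\iota h_0)}\Big)^t\,dt.
\]
The hypothesis $\widetilde\Psi(\frac23)=0$ cancels the pole of $\zeta_\lambda(3t)$. So the integrand is holomorphic for $\Re t>0$, and it decays rapidly on vertical lines. Put
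\[
H=X^\epsilon L^2N(cf)YY'/D.
\]
The terms with $N(\iota h_0)>H$ are negligible, as we see by moving the line far to the right. In the other terms we move it to $\Re t=\epsilon$.

\emph{Step 4: the dual sum.} Fix $t$ and one of the $O(\log X)$ values of $\iota$. It remains to bound
\[
\frac{X^\epsilon D}{L^2Nf\,(YY'Nc)^{1/2}}\psum_{Nl<2L}\ \sum_{Nh_0\le H}\Big|\sum_{(n,n')=1}\alpha(n)\overline\chi_n(l)\tilde g(h_0,n)\,\overline{\alpha'(n')\overline\chi_{n'}(l)\tilde g(h_0,n')}\Big|.
\]
Here $\alpha$ and $\alpha'$ do not depend on $l$ or $h_0$, and $|\alpha(n)|\le|a(vn)|$, $|\alpha'(n')|\le|a(v'n')|$. Detect $(n,n')=1$ by $\sum_{j\mid n,\,j\mid n'}\mu(j)$. For each $j$ apply Cauchy--Schwarz and Lemma \ref{lem:gls}, and then sum over $j$ by Cauchy--Schwarz and the divisor bound. The result is
\[
\ll X^\epsilon\Big(\frac{BB'}{Nc}\Big)^{1/2}a_va_{v'},\qquad B=\frac{D}{L^2Y\,Nf}\big(LY+LH+(LHY)^{2/3}\big),
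\]
where $B'$ is defined in the same way with $Y'$ in place of $Y$. Since $L\le M^{1/2}$ and $(Nc)^2\le N(vv')$, we have
\begin{align*}
X^{-\epsilon}B&\ll D+LY'Nc+\big(DYY'^2(Nc)^2\big)^{1/3}\\
&\le D+M^{3/2}\frac{Nc}{Nv'}+D^{1/3}M\ll(D+M^{3/2})\max\Big(1,\frac{Nc}{Nv'}\Big).
\end{align*}
The same holds for $B'$ with $v$ in place of $v'$. The product of the two maxima is at most $Nc$, and the proposition follows.
\end{proof}

\begin{corollary}\label{cor:scales}
For every $R\ge1$,
\[
\fsum_{Nd\le D}|F(d)|^2\ll X^\epsilon\Big(R^{2/3}\fsum_{Nd\le D/R}|F(d)|^2+(D+R^{2/3}M^{3/2})\|a\|^2\Big).
\]
By conjugation, the same holds with $\overline\chi_m$ in place of $\chi_m$.
\end{corollary}

\begin{proof}
Take a smooth $\Psi_0\ge0$, supported in $[\frac14,2]$ and equal to $1$ on $[\frac12,1]$, and let $S(D)=\sum^\flat\Psi_0(Nd/D)|F(d)|^2$. The proposition applies to $\Psi(x)=\Psi_0(x)-2^{2/3}\Psi_0(2x)$ and gives
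\[
S(D)=2^{2/3}S(D/2)+O\big(X^\epsilon(D+M^{3/2})\|a\|^2\big).
\]
Iterate this $j$ times, where $2R\le2^j<4R$. This bounds the terms with $D/2\le Nd\le D$. Now sum over dyadic ranges.
\end{proof}

\section{The Twisted Double Dirichlet Series}

Fix $\eta\in\cE$ and a character $\rho$ modulo $9$, extended by zero to elements that are not primary. We usually omit them from the notation. Define $\eta_1\in\cE$ by $\chi_q(\eta_1)=\rho(q)\chi_q(\lambda\eta^2)$. For coprime squarefree $d$ and $r$, put
\begin{align}
\cY_{d,r}(s,w)&=\sum_k\frac{\rho(k)\chi_d(k)\,\psi(\eta rk,z)}{(Nk)^u},\label{eq:Y}\\
\cZ_{d,r}(s,w)&=81^{-u}\gamma(u)\sum_{m\ne0}\frac{\widehat\rho(m)\overline\chi_d(m)\,\cL(\eta_1r^2m,w)}{(Nm)^s}.\label{eq:Z}
\end{align}
A star on a double series denotes multiplication by
\[
\Pi(s,w)=s(1-w)(z-\tfrac43)(z-\tfrac23)\zeta_\lambda(3z-2).
\]
We use the three tubes
\[
\cR_1=\{\sigma<0,\ \Re w>\tfrac32\},\quad \cR_2=\{\Re w>1,\ \Re z>2\},\quad \cR_3=\{\sigma>1,\ \Re z>2\}.
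\]
By \eqref{eq:crude}, the series for $\cY^*_{d,r}$ converges on $\cR_1$, and the series for $\cZ^*_{d,r}$ converges on $\cR_3$. The squarefree sieve produces only $r=1$, but the relations between the two series bring in other values of $r$. The symbol $\vartheta$ stands for a number of modulus $1$ which is independent of $s$ and $w$, and which may change at each occurrence.

\subsection{Local Relations}

For each $p$, let $G=\sum_{a,b\ge0}g(p^a,p^b)x^ay^b$. Let $U$ be the part of $G$ with $b\ge2$, let $V=x/(1-x)$ be the part with $a\ge1$ and $b=0$, and let $W$ be the part with $a\ge1$. Put
\[
T=P\,\overline{g(p)}\,xy^2(1+g(p)y),\qquad \alpha=P^2y^3,\qquad\beta=P^3x^3y^3.
\]
From \eqref{eq:g2} we read off $W=U+V$ and $U-\beta G=P\overline{g(p)}xy^2-P^2x^2y^3/(1-x)$. Therefore
\begin{gather}
T=U+\alpha V-\beta G,\qquad W=U+V,\label{eq:loc1}\\
(1-\alpha)U=T-\alpha W+\beta G,\qquad(1-\alpha)V=W-T-\beta G.\label{eq:loc2}
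\end{gather}

To turn these into global identities, suppose that we are given a series $H_p=\sum H_p(a,b)x^ay^b$ for each $p$, with $H_p(a,b)\ll_p P^b$ and with $H_p=G$ for all but finitely many $p$. For $k=\prod p^{a_p}$ and $q=\prod p^{b_p}$, define
\[
h(k,q)=\prod_pH_p(a_p,b_p)\prod_{\{p,p'\}}\chi_p(p')^{2b_pb_{p'}-a_pb_{p'}-a_{p'}b_p},\qquad \cD[H]=\sum_{k,q}\frac{\rho(k)\overline\chi_q(\eta)h(k,q)}{(Nk)^u(Nq)^z}.
\]
The second product is over unordered pairs of distinct primes. The series converges absolutely for $\sigma<0$ and $\Re z>2$. If every $H_p$ equals $G$, then $h(k,q)=g(k,q)$ by \eqref{eq:g1}.

The series $\cD[H]$ is linear in each $H_p$. Multiplying $H_p$ by $x^3$ or $y^3$ multiplies $\cD[H]$ by $P^{-3u}$ or $P^{-3z}$, because all the characters involved have order dividing $3$. So $\alpha$ and $\beta$ act as the scalars $P^{2-3z}$ and $P^{-3w}$. We write $\cD[T_dW_r]$ for the series with $H_p=T$ at $p\mid d$, with $H_p=W$ at $p\mid r$, and with $H_p=G$ elsewhere. We define $\cD[U_dV_r]$ in the same way.

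\begin{lemma}\label{lem:ident}
The function $\cD^*[U_dV_r]$ is holomorphic on $\cR_2\cup\cR_3$, with polynomial growth in $N(dr)$, $s$ and $w$. On $\cR_2$ we have
\begin{equation}\label{eq:R2}
\cD^*[U_dV_1]\ll(Nd)^{-2}(1+|s|+|w|)^A.
\end{equation}
Moreover,
\begin{equation}\label{eq:ident}
\cD[T_dW_r]=\vartheta\,(Nd)^{1/2-s-2w}(Nr)^{-u}\cY_{d,r},\qquad \cD[U_dV_r]=\vartheta\,(Nd)^{-2w}(Nr)^{-u}\cZ_{d,r}.
\end{equation}
\end{lemma}

\begin{proof}
The series $T$ is $P\overline{g(p)}xy^2$ times the part of $G$ with $a=0$. So the terms of $\cD[T_dW_r]$ are indexed by pairs $(dk,d^2q)$ with $(k,d)=1$ and $r\mid k$. On passing from $(k,q)$ to $(dk,d^2q)$, the exponent of $\chi_p(p')$ increases modulo $3$ by $a_{p'}$ if $p\mid d$ and $p'\nmid d$, and by $1$ if $pp'\mid d$. Hence
\[
h(dk,d^2q)=Nd\cdot\overline{g(d)}\,\chi_d(k)g(k,q),
\]
which gives the first identity in \eqref{eq:ident}.

Next, by \eqref{eq:g1},
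\begin{equation}\label{eq:qsum}
\cD[U_dV_r]=\frac{\rho(r)}{(Nr)^u}\sum_{d^2\mid q}\frac{\overline\chi_q(\eta r)}{(Nq)^z}\zeta(u,\phi_q),\qquad \phi_q(k)=\rho(k)g(k,q).
\end{equation}
The function $\phi_q$ is periodic modulo $9q$. Writing the residues as $qx_1+9x_2$ and opening the Gauss sum, we get $\widehat\phi_q(m)=Nq\cdot\rho(q)\widehat\rho(m)\overline\chi_q(9\lambda)\chi_q(m)$. As $9\lambda=\lambda^5$, formula \eqref{eq:poisson} gives
\begin{equation}\label{eq:flip}
\zeta(u,\phi_q)=81^{-u}\gamma(u)(Nq)^s\rho(q)\chi_q(\lambda)\sum_{m\ne0}\frac{\widehat\rho(m)\chi_q(m)}{(Nm)^s}\qquad(\sigma>1).
\end{equation}
For $\sigma<0$ we use $|\phi_q|\le Nq$. The Phragm\'en--Lindel\"of principle then yields
\[
s(Nq)^{-s}\zeta(u,\phi_q)\ll(Nq)^{\max(0,1-\sigma)+\epsilon}(1+|s|)^A.
\]
So \eqref{eq:qsum}, multiplied by $\Pi$, converges on $\cR_2$ and satisfies \eqref{eq:R2}. On $\cR_2\cap\cR_3$ we insert \eqref{eq:flip}, replace $q$ by $d^2q$, and sum over $q$ first. This gives the second identity in \eqref{eq:ident}, and with it the continuation to $\cR_3$.
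\end{proof}

\subsection{Continuation and Functional Equation}

Apply \eqref{eq:loc1} at each prime dividing $dr$, and use \eqref{eq:ident}. We obtain
\begin{equation}\label{eq:YZ}
\cY^*_{d,r}=(Nd)^{s-1/2}\sum_{\substack{d=d_1d_2d_3\\r=r_1r_2}}\vartheta\,(Nd_2)^{1-2s-w}(Nd_3)^{-w}(Nr_1)^{1-s-2w}\,\cZ^*_{d_1r_1,\,d_2r_2}.
\end{equation}

\begin{proposition}\label{prop:FE}
The function $\cY^*_{d,r}$ is entire, and $\cZ^*_{d,r}$ is holomorphic for $\Re z>\frac23$. Both have polynomial growth in $N(dr)$, $s$ and $w$. For $\Re z<\frac43$,
\begin{equation}\label{eq:FE}
\cY^*_{d,r}(s,w;\eta,\rho)=(Nr)^{1-z}\sum_{\eta',\rho'}c_{\eta',\rho'}(z)\,\cY^*_{d,r}(1-w,1-s;\eta',\rho').
\end{equation}
The coefficients are holomorphic and $O((1+|z|)^A)$. They depend on $\eta$, $\rho$ and $r\bmod9$, but not on $d$. For $\Re s=\Re w=\frac12$,
\begin{equation}\label{eq:ZY}
|\cZ^*_{d,r}|\ll N(dr)^\epsilon\sum_{\substack{d=d_1d_2d_3\\r=r_1r_2r_3}}N(d_2d_3)^{-1/2}\,|\cY^*_{d_1r_1,\,d_2r_2}|.
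\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:Y}, \eqref{eq:YZ} and Lemma \ref{lem:ident}, $\cY^*_{d,r}$ is holomorphic with polynomial growth on the tube $\cR_1\cup\cR_2\cup\cR_3$. The convex hull of $\cR_2\cup\cR_3$ is $\{\Re z>2\}$, and $\Re z$ is unbounded below on $\cR_1$. So the hull of the union is $\mathbb{C}^2$, and Bochner's theorem applies.

The relations \eqref{eq:loc2} give
\begin{equation}\label{eq:inverse}
\cD^*[U_dV_r]=\prod_{p\mid dr}(1-P^{2-3z})^{-1}\sum_{\substack{d=d_1d_2d_3\\r=r_1r_2r_3}}\mu(d_2r_1r_3)\frac{(Nd_2)^{2-3z}}{N(d_3r_3)^{3w}}\,\cD^*[T_{d_1r_1}W_{d_2r_2}].
\end{equation}
Together with \eqref{eq:ident}, this continues $\cZ^*_{d,r}$ to $\Re z>\frac23$. For $\Re s=\Re w=\frac12$, the coefficient of $\cY^*_{d_1r_1,d_2r_2}$ in $\cZ^*_{d,r}$ is $\ll N(dr)^\epsilon N(d_2d_3r_1r_3^2)^{-1/2}$. This proves \eqref{eq:ZY}.

Finally, let $\sigma<-\frac12$, $\Re w>\frac32$ and $\Re z<\frac43$. Apply Lemma \ref{lem:kubota} to each term of \eqref{eq:Y}, and expand $\rho(k)c_{\eta,\eta'}(rk,z)$ in characters $\rho'(k)$ modulo $9$. This replaces $(u,z)$ by $(u+z-1,2-z)$, that is, $(s,w)$ by $(1-w,1-s)$. The factor $s(1-w)$ is invariant. So \eqref{eq:FE} holds in this region, and hence for all $\Re z<\frac43$.
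\end{proof}

\section{The Mean Square}

In this section, sums over $d$ are over squarefree $d$ coprime to $r$.

\begin{theorem}\label{thm:ms}
For $\Re s=\Re w=\frac12$, $D\ge1$ and squarefree $r$,
\[
\sum_{Nd\le D}\big(|\cY^*_{d,r}(s,w)|^2+|\cZ^*_{d,r}(s,w)|^2\big)\ll(D\,Nr)^{1+\epsilon}(1+|s|+|w|)^A.
\]
\end{theorem}

For $r=1$ this is the Lindel\"of bound on average over $d$. Once a size $X\geq2$ and a height $\tau\ge1$ have been specified, we write $f\lle g$ if for each $\epsilon>0$ there is an $A$ such that $f\ll X^\epsilon\tau^Ag$. A quantity is \emph{negligible} if it is $\lle X^{-10}$.

\subsection{Bounding the Coefficients}

We first need a second moment bound of a familiar type (compare \cite{DDDS}), with the additional weight $\nu$.

\begin{lemma}\label{lem:coeff}
Let $r$ be squarefree, $\eta\in\cE$, $M\ge1$, $\Re w=\frac12$ and $\Re z=1$. With $X=2M\,Nr$ and $\tau=|w|+|z|$,
\[
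\sum_{Nm\le M}\nu(m)\big(|\cL(\eta r^2m,w)|^2+|\psi^*(\eta rm,z)|^2\big)\lle M(Nr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $m=m_0n$, where $n$ is the product of the primes $p\nmid r$ with $p\,\|\,m$. Let $m_1$ be the product of the primes dividing $m_0$. The Euler factor of $\sum\nu(m_0)Nm_1(Nm_0)^{-1-\epsilon}$ is $1+O(P^{-1-\epsilon})$ for $p\nmid r$ and $O(1)$ for $p\mid r$, so this sum is $\lle1$. It therefore suffices to show, for fixed $m_0$, that the unweighted sum over $Nn\le Y=M/Nm_0$ is $\lle Y(Nr)^{1/2}Nm_1$.

For $|b(q)|\le1$ and $C\geq1$ we have
\begin{equation}\label{eq:poly}
\psum_{Nn\le Y}\Big|\sum_{Nq\le C}\frac{b(q)\chi_q(n)}{(Nq)^{1/2}}\Big|^2\ll(YC)^\epsilon(Y+CY^{1/2}).
\end{equation}
To see this, write $q=q_1q_2^2$ with $q_1$ squarefree, use Cauchy--Schwarz with the weight $1/Nq_2$, and apply Lemma \ref{lem:ls}.

The character $q\mapsto\chi_q(\eta r^2m_0n)$ is induced by a primitive Hecke character of conductor dividing $9rm_1n$. Its value at a primary $q$ is $b(q)\chi_q(n)$, with $b$ independent of $n$. The missing Euler factors are $\lle1$. Apply the approximate functional equation \cite[Theorem 5.3]{IK}, truncate at $C=X^\epsilon(YN(rm_1))^{1/2}$, and write the weights as Mellin integrals. Then \eqref{eq:poly} gives the bound $YN(rm_1)^{1/2}$ for the mean square of $\cL$, which is enough.

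For $\psi^*$ we first lower the exponents in $m_0$. Let $p\nmid k$, and let $\psi_j$ be the series $\psi^*(p^jk,z)$ restricted to $p\nmid q$. It depends only on $j\bmod3$, and by \eqref{eq:g1},
\[
\psi^*(p^ak,z)=\sum_{b=0}^{a+1}g(p^ak,p^b)P^{-bz}\psi_{a+b}.
\]
For $\Re z=1$ the coefficients have modulus at most $1$. For $a=0,1,2$ the right side is
\[
\psi_0+g(k,p)P^{-z}\psi_1,\qquad \psi_1+\overline{g(k,p)}P^{1-2z}\psi_0,\qquad(1-P^{2-3z})\psi_2.
\]
The first two forms have determinant $1-P^{2-3z}$, of modulus at least $\frac34$. Solving for the $\psi_j$ gives $\psi^*(p^ak,z)\ll(a+2)\max_{0\le j\le2}|\psi^*(p^jk,z)|$. Apply this at each $p\mid m_0$. It remains to prove that
\begin{equation}\label{eq:k0}
\psum_{Nn\le Y,\ (n,k_0)=1}|\psi^*(\eta k_0n,z)|^2\lle Y(Nk_0)^{1/2}\qquad\text{for each }k_0\mid rm_1^2.
\end{equation}

Put $C=(YNk_0)^{1/2}$ and $k=\eta k_0n$. By Cauchy's theorem,
\[
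\psi^*(k,z)=\frac1{2\pi i}\int_{(1)}\big(\psi^*(k,z+t)C^t+\psi^*(k,z-t)C^{-t}\big)e^{t^2}\frac{dt}t.
\]
Apply Lemma \ref{lem:kubota} to the second term, noting that $N(k_0n)/C\le C$, and expand the series $\psi$. The terms with $Nq>X^\epsilon C$ are negligible on moving the line to the right. For the other terms we move it to $\Re t=\epsilon$. So it suffices to prove \eqref{eq:k0}, uniformly in $\eta'\in\cE$ and real $y$, with $\psi^*$ replaced by
\[
\sum_{Nq\le X^\epsilon C}g(\eta'k_0n,q)(Nq)^{-1-\epsilon-iy}.
\]
By \eqref{eq:g2}, a nonzero term has $q=q_0f^2q_1$, where $q_0\mid k_0^2$, $f\mid n$, and $q_1$ is squarefree and coprime to $k_0n$. Then
\[
g(\eta'k_0n,q)=g(\eta'k_0n,q_0f^2)\,g(q_1)\overline\chi_{q_1}(\eta'k_0q_0f^2)\,\overline\chi_{q_1}(n),
\]
and the first factor has modulus at most $Nq_0(Nf)^{3/2}$. Use Cauchy--Schwarz over the $O(X^\epsilon)$ pairs $(q_0,f)$. This leaves the weight $1/Nf$ times the square of a sum over $q_1$ whose conjugate is of the type in \eqref{eq:poly}. We relax $f\mid n$ to $Nf\le Y$ and apply \eqref{eq:poly}. This proves \eqref{eq:k0}.
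\end{proof}

\subsection{The Short Sums}

Call $\kappa>0$ \emph{admissible} if there is an $A$ such that
\begin{equation}\label{eq:adm}
\sum_{Nd\le D}|\cY^*_{d,r}(s,w)|^2\ll(D\,Nr)^{1+\kappa}(1+|s|+|w|)^A
\end{equation}
for all $D,r,\eta,\rho$ and all $s,w$ with real part $\frac12$. By Proposition \ref{prop:FE}, some $\kappa$ is admissible. If $\kappa$ is admissible, then also
\begin{equation}\label{eq:admZ}
\sum_{Nd\le D}|\cZ^*_{d,r}(s,w)|^2\ll(D\,Nr)^{1+\kappa+\epsilon}(1+|s|+|w|)^A.
\end{equation}
Indeed, square \eqref{eq:ZY} using Cauchy--Schwarz and the divisor bound, and fix $d_2,d_3$ and the $r_i$. Since $N(d_1r_1)N(d_2r_2)\le D\,Nr$, we can apply \eqref{eq:adm} to the sum over $d_1$. The remaining sum of $1/N(d_2d_3)$ is logarithmic.

Fix $X\geq2$ and $\tau\ge1$. A \emph{weight} is a function $\Omega(s,w)$, independent of $d$ and holomorphic for $\Re z>\frac23$, such that for every $j$ it is $O(\tau^A(1+|s|+|w|)^{-j})$ with some $A=A(j)$. For $M>0$ define
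\begin{align*}
I_{d,r}(M)&=\int_{(1/2)}\Big|\int_{(1/2)}(\cZ^*_{d,r}\Omega)(s,w)M^{s-1/2}\,ds\Big|\,|dw|,\\
J_{d,r}(M)&=\int_{(1)}\Big|\int_{(1/2)}(\cY^*_{d,r}\Omega)(1-u,z+u-1)M^{u-1/2}\,du\Big|\,|dz|.
\end{align*}

\begin{lemma}\label{lem:short}
Let $\kappa$ be admissible. If $D\,Nr\le X$ and $M^3Nr\le X^2$, then
\[
\sum_{Nd\le D}\big(I_{d,r}(M)^2+J_{d,r}(M)^2\big)\lle X^{1+2\kappa/3}.
\]
\end{lemma}

\begin{proof}
Let $F(d)$ be the inner integral in $I_{d,r}(M)$. All the bounds below hold with an extra factor $(1+|w|)^{-j}$ for any $j$. By Minkowski's inequality it is therefore enough to treat a fixed $w$. We also fix the class of $d$ modulo $9$.

Move the line to $\Re s=2$ and insert \eqref{eq:Z}. This gives
\[
F(d)=\sum_{m\ne0}\frac{\widehat\rho(m)\overline\chi_d(m)\cL(\eta_1r^2m,w)}{(Nm)^{1/2}}\,\Xi\Big(\frac{Nm}{M}\Big),\qquad \Xi(y)=\int_{(2)}81^{-u}\gamma(u)\,\Pi\,\Omega\,y^{1/2-s}\,ds.
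\]
The last integrand is holomorphic for $\Re s>\frac12$, so $\Xi(y)\lle y^{-c}$ for each fixed $c>0$. By \eqref{eq:crude}, the terms with $Nm>X^\epsilon M$ are negligible. In the other terms take $c=\epsilon$, write $m=\iota m'$ with $m'$ primary, and note that $\chi_d(\iota)$ depends only on the class of $d$. Thus, up to a negligible error,
\[
F(d)=\sum_{Nm'\le X^\epsilon M}a(m')\overline\chi_{m'}(d),
\]
with coefficients independent of $d$. Lemma \ref{lem:coeff}, applied in dyadic ranges for each of the $O(\log X)$ values of $\iota$, gives $\|a\|^2\lle(Nr)^{1/2}$.

On the other hand, the original integral for $F(d)$ and \eqref{eq:admZ} show that
\[
\sum_{Nd\le D/R}|F(d)|^2\lle(X/R)^{1+\kappa}\qquad(R\geq1).
\]
Our assumptions imply that $D(Nr)^{1/2}\le X$ and $M^{3/2}(Nr)^{1/2}\le X$. Hence Corollary \ref{cor:scales} yields
\[
\sum_{Nd\le D}|F(d)|^2\lle R^{-1/3}X^{1+\kappa}+R^{2/3}X.
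\]
The choice $R=X^\kappa$ proves the bound for $I_{d,r}$.

For $J_{d,r}$ we fix $z$, move the inner line to $\Re u=2$, and insert \eqref{eq:Y}. The inner integral becomes
\[
\sum_k\frac{\rho(k)\chi_k(d)\psi^*(\eta rk,z)}{(Nk)^{1/2}}\,\Xi\Big(\frac{Nk}{M}\Big),\qquad \Xi(y)=\int_{(2)}s(1-w)\,\Omega\,y^{1/2-u}\,du.
\]
The same argument applies, with \eqref{eq:adm} in place of \eqref{eq:admZ}.
\end{proof}

\subsection{The Iteration}

\begin{proof}[Proof of Theorem \ref{thm:ms}]
Let $\kappa$ be admissible. We show that $3\kappa/4$ is admissible. Then every $\kappa>0$ is admissible, and the theorem follows from \eqref{eq:adm} and \eqref{eq:admZ}.

Fix $s_0,w_0$ with real part $\frac12$. Put $X=2D\,Nr$ and $\tau=1+|s_0|+|w_0|$, and take the weight $\Omega=\exp((s-s_0)^2+(w-w_0)^2)$. For $y_1,y_2>0$ let
\[
F_d(y_1,y_2)=\int_{(1/2)}\int_{(1/2)}(\cY^*_{d,r}\Omega)(s,w)\,y_1^{s-1/2}y_2^{w-1/2}\,ds\,dw.
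\]
By Mellin inversion,
\begin{equation}\label{eq:inv}
|\cY^*_{d,r}(s_0,w_0)|\ll\int_0^\infty\!\!\int_0^\infty|F_d(y_1,y_2)|\frac{dy_1\,dy_2}{y_1y_2}.
\end{equation}
Moving each line by $\pm1$ gives $F_d\ll(X\tau)^{A_0}\min(y_1,y_1^{-1})\min(y_2,y_2^{-1})$, with an absolute constant $A_0$. So, with a negligible error, we may restrict \eqref{eq:inv} to $|\log y_i|\le(A_0+10)\log X$.

We bound $F_d$ in three ways. Define
\[
K_d(M)=\sum_{\substack{d=d_1d_2d_3\\r=r_1r_2}}N(d_2d_3)^{-1/2}\,I_{d_1r_1,\,d_2r_2}\Big(\frac{M}{N(d_2^2r_1)}\Big).
\]
\begin{enumerate}
\item By \eqref{eq:YZ}, we have $|F_d|\le K_d(M_1)$ with $M_1=y_1Nd$.
\item In the variables $u,z$ we have $y_1^{s-1/2}y_2^{w-1/2}=(y_2/y_1)^{u-1/2}y_2^{z-1}$. So $|F_d|\le J_{d,r}(M_2)$ with $M_2=y_2/y_1$.
\item Apply \eqref{eq:FE}, substitute $(s,w)\mapsto(1-w,1-s)$, and then use \eqref{eq:YZ}. This gives $|F_d|\le K_d'(M_3)$ with $M_3=N(dr)/y_2$. Here $K'_d$ is the sum over $\eta',\rho'$ of the quantities $K_d$ formed with $\eta',\rho'$ and the weight $c_{\eta',\rho'}(2-z)\Omega(1-w,1-s)$.
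\end{enumerate}

Since $M_1M_2M_3=(Nd)^2Nr$, at least one $M_i$ is at most $M_0=(X^2/Nr)^{1/3}$. Cover the domain of integration by the three regions $M_i\le M_0$, and in the $i$th region take $M_i$ as one of the two variables. The other variable contributes $O(\log X)$. Hence, with an absolute constant $A_1$,
\begin{equation}\label{eq:three}
|\cY^*_{d,r}(s_0,w_0)|\lle1+\int_{X^{-A_1}}^{M_0}\big(K_d(M)+J_{d,r}(M)+K'_d(M)\big)\frac{dM}{M}.
\end{equation}

Let $M\le M_0$. Lemma \ref{lem:short} applies directly to $J_{d,r}(M)$. For $K_d(M)$, use Cauchy--Schwarz and the divisor bound, and fix $d_2,d_3,r_1,r_2$. We have
\[
N(d_1r_1)N(d_2r_2)\le X,\qquad\Big(\frac{M}{N(d_2^2r_1)}\Big)^3N(d_2r_2)\le M^3Nr\le X^2,
\]
so the lemma applies to the sum over $d_1$. Therefore
\[
\sum_{Nd\le D}K_d(M)^2\lle\sum_{N(d_2d_3)\le D}\frac{X^{1+2\kappa/3}}{N(d_2d_3)}\lle X^{1+2\kappa/3},
\]
and the same holds for $K_d'$. Now \eqref{eq:three} gives $\sum_{Nd\le D}|\cY^*_{d,r}(s_0,w_0)|^2\lle X^{1+2\kappa/3}$. Taking $\epsilon=\kappa/12$ shows that $3\kappa/4$ is admissible.
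\end{proof}

\section{The Squarefree Sieve}

We now prove Theorem \ref{thm:cont}.

\subsection{The Unconditional Region}

Let $q\equiv1\pmod9$. Then $\chi_q$ is trivial on units and on $\lambda$, and $\widehat\chi_q(k)=g(k,q)$. By \eqref{eq:poisson},
\[
L(s,\chi_q)=\frac{\gamma(s)}{1-3^{s-1}}(Nq)^{-s}\sum_k\frac{g(k,q)}{(Nk)^u}\qquad(\sigma<0).
\]
Detect the congruence by characters, and the squarefree condition by $\sum_{d^2\mid q}\mu(d)$. For $\sigma<0$ and $\Re z>2$ we obtain, with $\rho$ trivial,
\begin{equation}\label{eq:sieve}
(1-w)(z-\tfrac43)\cA(s,w)=\frac{\gamma(s)}{9s(1-3^{s-1})(z-\frac23)\zeta_\lambda(3z-2)}\sum_{\eta\in\cE}\sum_d\mu(d)\cD^*[U_dV_1].
\end{equation}
Since $\gamma(0)=0$, the factor in front of the sums is holomorphic with polynomial growth for $\sigma<1$ and $\Re z>1$.

Let $\Delta_D(s,w)$ be the part of the double sum with $D\le Nd<2D$. By Proposition \ref{prop:FE}, it is holomorphic with polynomial growth for $\Re z>\frac23$. For $\Re s=\Re w=\frac12$ we have $|\cD^*[U_dV_1]|=|\cZ^*_{d,1}|/Nd$. So Theorem \ref{thm:ms} and \eqref{eq:R2} give
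\[
\Delta_D(s,w)\ll(1+|s|+|w|)^A\times\begin{cases}D^\epsilon&\text{if }\Re s=\Re w=\frac12,\\ D^{-1}&\text{on }\cR_2.\end{cases}
\]

Write $(s,w)=\mathbf x+i\mathbf y$, with $\mathbf x$ in a compact subset of the base of $\cR$, and put $\mathbf x_0=(\frac12,\frac12)$. For a small fixed $\delta>0$, the point $\mathbf x_1=\mathbf x_0+(\mathbf x-\mathbf x_0)/\delta$ lies in the base of $\cR_2$. Apply the three lines theorem on $0\le\Re t\le1$ to
\[
t\longmapsto e^{t^2}\Delta_D\big(\mathbf x_0+t(\mathbf x_1-\mathbf x_0)+i\mathbf y\big).
\]
At $t=\delta$ we get $\Delta_D(s,w)\ll D^{\epsilon-\delta}(1+|s|+|w|)^A$. Summing over $D=2^j$ shows that the double sum in \eqref{eq:sieve} continues to $\cR$ with polynomial growth.

Thus $\cA^\circ$ is holomorphic with polynomial growth on $\cR\cap\{\sigma<1\}$. The same is true on $\cR_2$, by its definition and the convexity bound for $L(s,\chi_q)$. These two tubes overlap, and the convex hull of their union is $\cR$. This proves the first part of Theorem \ref{thm:cont}, and hence Theorem \ref{thm:main}.

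\begin{remark}\label{rem:family}
Over $K$, the family in \cite{DIPP} consists of the functions $\sum_m\chi_q(m)(Nm)^{-s}$, with $m$ primary, for all squarefree primary $q$. Apply \eqref{eq:poisson} to $\chi_q\mathbf 1_{m\equiv1\,(3)}$. This gives \eqref{eq:sieve} with $1/(9(1-3^{s-1}))$ replaced, for each $\eta$, by $9^{-s}\sum_\iota e(\iota/(3\lambda))(N\iota)^{s-1}$, summed over the $\iota$ that equal $\eta$ up to a cube. These coefficients are holomorphic and bounded on vertical lines for $\sigma<1$. So the error terms of Theorem \ref{thm:main} hold for that family too, with different constants in the main terms.
\end{remark}

\subsection{Using a Zero-Free Half-Plane}

Assume the hypothesis of Theorem \ref{thm:zero}. By the usual argument with the Borel--Carath\'eodory and three circles theorems,
\begin{equation}\label{eq:recip}
1/\cL(k,t)\ll\big(Nk\,(1+|t|)\big)^\epsilon\qquad(\Re t>\theta).
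\end{equation}
This includes $1/\zeta_\lambda(t)$, as the case $k=1$. We also have
\begin{equation}\label{eq:means}
\begin{aligned}
\sum_{Nm\le M}|(w-1)\cL(\eta m,w)|&\ll M^{1+\max(0,\,1/2-\Re w)+\epsilon}(1+|w|)^A&&(\Re w>0),\\
\sum_{Nm\le M}|\psi^*(\eta m,z)|&\ll M^{1+\max(0,\,1-\Re z)+\epsilon}(1+|z|)^A&&(\Re z>\tfrac12).
\end{aligned}
\end{equation}
On the lines $\Re w=\frac12$ and $\Re z=1$, these follow from Lemma \ref{lem:coeff}. On the lines $\Re w=-\epsilon$ and $\Re z=\frac12-\epsilon$, they follow from the functional equations. They are trivial in the half-planes of absolute convergence. In between, apply the Phragm\'en--Lindel\"of principle to the sums with arbitrary coefficients of modulus $1$ in place of absolute values.

By \eqref{eq:recip} and \eqref{eq:means}, the expansion \eqref{eq:msum} continues $\cA^\circ$, with polynomial growth, to
\[
\cR_4=\{\Re w>\theta/2,\ \sigma>1,\ \Re z>\tfrac32\}.
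\]
Next consider
\[
\cR_5=\{\Re z>(2+\theta)/3,\ \sigma<0,\ \Re w>1\}.
\]
On this tube, \eqref{eq:inverse}, \eqref{eq:ident} and \eqref{eq:Y} give
\[
\psum_d|\cD^*[U_dV_1]|\ll|s(1-w)|\sum_{d_1,d_3}\frac{N(d_1d_3)^\epsilon}{(Nd_1)^{\Re(z+w)-1/2}(Nd_3)^{3}}\sum_{d_2,k}\frac{|\psi^*(\eta d_2k,z)|}{N(d_2k)^{1-\sigma-\epsilon}}.
\]
The first sum converges because $\Re(z+w)>\frac{11}6$, and the second converges by \eqref{eq:means} and the divisor bound. So \eqref{eq:sieve} and \eqref{eq:recip} continue $\cA^\circ$ to $\cR_5$, again with polynomial growth.

Finally, apply Bochner's theorem to $\cR\cup\cR_4\cup\cR_5$. The base of the convex hull is stable under increasing $\Re w$, and its closure contains the three points
\[
\Big(\frac{\theta-1}{3},1\Big),\qquad\Big(\frac12,\frac12\Big),\qquad\Big(\frac{3-\theta}{2},\frac\theta2\Big).
\]
Over $0\le\sigma\le1$, the broken line through these points is the graph of $b_\theta$. This completes the proof of Theorem \ref{thm:cont}, and hence of Theorem \ref{thm:zero}.

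\end{document}
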